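\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\HL}{H_{\mathrm L}}
\newcommand{\HR}{H_{\mathrm R}}
\newcommand{\EL}{E_{\mathrm L}}
\newcommand{\ER}{E_{\mathrm R}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\dott}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\range}{range}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{A polynomial-time basis-update \& Galerkin algorithm\\
for gapped spin chains with power-law interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
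\maketitle

\begin{abstract}
We give a deterministic algorithm for the ground state of a gapped quantum spin
chain whose two-body interactions decay with the distance $d$ like
$d^{-\alpha}$. For every $\alpha>2$, it reaches accuracy $\varepsilon$ with a
number of operations polynomial in the chain length and in $1/\varepsilon$, and
it needs no initial guess. Such algorithms were known for finite-range
interactions. For power-law interactions, a matrix product approximation of
polynomial size was known to exist, but not how to find it in polynomial time.
The algorithm adapts the Basis-Update \& Galerkin (BUG) integrators of dynamical
low-rank approximation. It updates a basis of the left part of the chain along
an imaginary-time evolution whose right factor is never computed. We also prove
that the threshold is sharp: for every $\alpha<2$, the problem has no
polynomial-time algorithm unless $\mathsf{NP}=\mathsf{RP}$.
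\end{abstract}

\section{Introduction}\label{sec:1}

Chains of trapped ions, polar molecules and Rydberg atoms~\cite{defenu} are
modelled by Hamiltonians on $(\C^q)^{\otimes n}$ of the form
\begin{equation}\label{eq:H}
H=\sum_{i=1}^n H_i+\sum_{1\le i<l\le n}H_{il},\qquad
\norm{H_i}_2\le1,\qquad \norm{H_{il}}_2\le (l-i)^{-\alpha},
\end{equation}
where the Hermitian terms $H_i$ and $H_{il}$ act on the indicated sites and
$\norm{\cdot}_2$ is the operator norm. The basic computational task is to find
the ground state $\Omega$, the eigenvector of the smallest eigenvalue $E_0$.
Since $\Omega$ has $q^n$ entries, it is approximated by a matrix product state
(MPS), or tensor train,
\begin{equation}\label{eq:mps}
\psi(s_1,\dots,s_n)=G_1(s_1)\,G_2(s_2)\cdots G_n(s_n),
\end{equation}
in which the matrices $G_i(s_i)$ have at most $D$ rows and columns. The number
$D$ is the bond dimension.

The density matrix renormalization group~\cite{white92} optimizes
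\eqref{eq:mps} efficiently in practice, but it can stop in a local minimum.
Low-rank eigensolvers with rank control~\cite{bkp} refine an initial guess, which
has to be supplied. For finite-range interactions and a constant spectral gap,
the problem is nevertheless solved. The area law of Hastings~\cite{hastings}
shows that a polynomial bond dimension suffices. Landau, Vazirani and
Vidick~\cite{lvv} found the first polynomial-time algorithm, which was extended
and accelerated in~\cite{huang,alvv}. These algorithms rely on an approximate
ground-state projector given as a matrix product operator of polynomial size.

For power-law interactions with $\alpha>2$, the following is known:
\begin{itemize}
\item Kuwahara and Saito~\cite{ks} proved the area law for gapped ground states,
and obtained MPS approximations of quasi-polynomial bond dimension;
\item Achutha, Kim, Kimura and Kuwahara~\cite{achutha} constructed matrix product
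operators for the exponential of $H$, again of quasi-polynomial size;
\item Kim et al.~\cite{kim} showed that MPS approximations of polynomial bond
dimension exist, which places the ground-state energy problem in $\mathsf{NP}$.
They also proved a polynomial error bound for the simulation of real-time
dynamics from product states.
\end{itemize}
None of these results finds $\Omega$ in polynomial time, and to our knowledge
that problem has remained open. The finite-range algorithms do not settle it,
because the known operator constructions are only quasi-polynomial for general
Hamiltonians of the form~\eqref{eq:H}.

Our approach comes from dynamical low-rank approximation. Nobile and
Riffaud~\cite{nr} reinterpreted the BUG integrator~\cite{ckl} as follows. The
only role of the basis update is to produce bases that represent an explicit
time step exactly, in their case the step of the tangent-projected equation. A
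Galerkin projection onto these bases is then at least as accurate as that step,
and a truncation after each stage keeps the rank bounded. They use this
observation to reach high order in time. We use it for another purpose: if the
Galerkin step is bound to do as well as a trajectory contained in the bases,
then \emph{the trajectory itself need not be computable}. We shall build bases
for the left part of the chain that contain an imaginary-time trajectory of the
whole chain, without knowing the right part of that trajectory.

The resulting algorithm computes $\Omega$ to accuracy $\varepsilon$ with
$\mathrm{poly}(n,1/\varepsilon)$ operations for every $\alpha>2$ and every
constant gap (Theorem~\ref{th:global}). It requires neither translation
invariance, nor absence of frustration, nor a gapped path to a simpler
Hamiltonian. Theorem~\ref{th:hard} shows that the range of $\alpha$ cannot be
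extended below $2$ unless $\mathsf{NP}=\mathsf{RP}$.

Several ingredients are taken from earlier work. From~\cite{lvv} we take the
sweep over subspaces that nearly support $\Omega$, and the fact that truncation
nearly preserves overlaps with low-rank vectors; the sparse analogue of this fact
underlies the truncated power method~\cite{yz}. Enumerating a net of boundary
data is an idea of~\cite{aai,lvv}. Enriching a basis with the left factors of
$H$ is a heuristic of White~\cite{white05}, related to the enrichment
in~\cite{ds}. The control of nuclear norms by the interaction across a cut is
central to~\cite{kim}. The new element is the one-sided truncated evolution
and its analysis, which replace the approximate ground-state projector.

Section~\ref{sec:2} describes the algorithm and Section~\ref{sec:3} proves its
convergence. Section~\ref{sec:4} treats the case $\alpha<2$, and
Section~\ref{sec:5} lists what remains open.

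\section{The BUG sweep}\label{sec:2}

In this section and the next, $n\ge2$, $q\ge2$ and $\alpha>2$. We write
$\norm{\cdot}$ for the Euclidean or Frobenius norm and $\norm{\cdot}_*$ for the
nuclear norm. With $\zeta$ the Riemann zeta function, we set
\begin{equation}\label{eq:const}
N=3n,\qquad h=N^{-2},\qquad g=q^2\zeta(\alpha-1)\ge4 .
\end{equation}
Every partial sum of~\eqref{eq:H} has operator norm at most
$n(1+\zeta(2))\le N$.

\subsection{Basis update with an unknown right factor}

Fix a cut $j\in\{1,\dots,n-1\}$. We identify a vector $\psi$ with its
$q^j\times q^{n-j}$ unfolding, so that $(A\otimes B)\psi=A\psi B^\top$. Write
$H=\HL+\HR+V$, where $\HL$ and $\HR$ collect the terms on the sites $\le j$ and
$>j$, and $V=\sum_{i\le j<l}H_{il}$.

For $\mu=(i,s,t)$ with $i\le j$ and $1\le s,t\le q$, let $A_\mu$ be the matrix
unit $e_se_t^\top$ acting on site $i$, and let
$w_\mu=\sum_{l=j+1}^n(l-i)^{-\alpha}$. Each block of $H_{il}$ has norm at most
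$\norm{H_{il}}_2$, and at most $d$ pairs at distance $d$ cross the cut. Hence
\begin{equation}\label{eq:V}
V=\sum_\mu w_\mu A_\mu\otimes B_\mu,\qquad
\norm{A_\mu}_2\le1,\quad\norm{B_\mu}_2\le1,\quad \sum_\mu w_\mu\le g ,
\end{equation}
for suitable operators $B_\mu$ on the sites $>j$.

Consider an explicit Euler step for $\dot\psi=-H\psi$, starting from
$\psi=YZ^\top$. The usual K-step uses the right factor $Z$. The following step
acts on the left factor $Y$ alone.
\begin{enumerate}
\item \textbf{K-step.} Form the block row
\begin{equation}\label{eq:K}
\widehat Y=\bigl[\,(I-h\HL)Y,\ \ h\HL Y,\ \ (\sqrt{hw_\mu}\,A_\mu Y)_\mu\,\bigr].
\end{equation}
\item \textbf{Truncation step.} Regard $\widehat Y$ as a tensor with $j+1$
modes, the last one being the column index. Let $P_0=I$. For $i=1,\dots,j$,
unfold $P_{i-1}\widehat Y$ between the modes $i$ and $i+1$. Let $P_i$ be the
orthogonal projector onto the span of its $D$ leading left singular vectors,
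omitting those with singular value zero. We extend $P_i$ by the identity on all
later modes.
\item \textbf{Column compression.} Compute a thin singular value decomposition
(SVD) $P_j\widehat Y=U\Sigma G^*$ and return $\mathrm{BUG}_j(Y):=U\Sigma$.
\end{enumerate}
The second step is the tensor-train SVD~\cite{oseledets}. Its projectors are
nested, $P_j\le\dots\le P_1\le P_0$, so the range of $\mathrm{BUG}_j(Y)$ has an
orthonormal basis in MPS form with bond dimension at most $D$.

The range of $\widehat Y$ contains that of the Euler update $(I-hH)YZ^\top$ for
\emph{every} $Z$. The S-step of a BUG integrator would now compute the Galerkin
projection $P_j(I-hH)YZ^\top$. We never carry it out; it appears only in the
analysis.

\subsection{Extension to a sweep along the chain}

For a subspace $\Lc\subseteq(\C^q)^{\otimes j}$ with orthogonal projector
$P_\Lc$, define
\begin{equation}
\err(\Lc)=\norm{\Omega-(P_\Lc\otimes I)\Omega}.
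\end{equation}
The sweep constructs subspaces $\Lc_1,\dots,\Lc_{n-1}$ of dimension at most $D$
with small error. Given $\Lc_{j-1}$, the space $\Wc=\Lc_{j-1}\otimes\C^q$ has the
same error but may be too large. We extract a few vectors from it by Galerkin
problems, and then restore the accuracy by $K$ steps of $\mathrm{BUG}_j$.

In these Galerkin problems the sites $>j$ are replaced by a small auxiliary
space. Let $\ell$ and $p_0$ be integer parameters, let $\Delta$ be a lower bound
for the gap, and put $\theta=\Delta/(32q^\ell p_0)$. The set $\Tc_j$ consists of
all Hermitian matrices on $(\C^q)^{\otimes\min\{\ell,j\}}\otimes\C^p$, for
$1\le p\le p_0$, whose entries have real and imaginary parts in
$\theta\mathbb Z\cap[-3gp_0,3gp_0]$. A matrix $T\in\Tc_j$ acts on the last
$\min\{\ell,j\}$ of the sites $1,\dots,j$ and on $\C^p$. By a Ritz vector of an
operator in a subspace we mean any unit vector of that subspace which minimizes
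the Rayleigh quotient. Algorithm~\ref{alg} gives the complete method.

\begin{algorithm}[ht]
\caption{BUG sweep for the ground state}\label{alg}
\begin{algorithmic}[1]
\Require the terms of $H$; parameters $\Delta,\ell,p_0,K,D$.
\Ensure an MPS $\psi$ of bond dimension at most $D$.
\State $\Lc_0\gets\C$;
\For{$j=1,\dots,n-1$}
\State $\Wc\gets\Lc_{j-1}\otimes\C^q$;
\For{$T\in\Tc_j$}\Comment{Galerkin step}
\State $Y_T\gets$ Ritz vector of $\HL\otimes I+T$ in $\Wc\otimes\C^p$, as a
$q^j\times p$ matrix;
\EndFor
\State $Y_0\gets|\Tc_j|^{-1/2}\,[\,Y_T\,]_{T\in\Tc_j}$;
\For{$k=0,\dots,K-1$}\Comment{Basis update}
\State $Y_{k+1}\gets\mathrm{BUG}_j(Y_k)$;
\EndFor
\State $\Lc_j\gets\range(Y_K)$;
\EndFor
\State $\psi\gets$ Ritz vector of $H$ in $\Lc_{n-1}\otimes\C^q$.
\end{algorithmic}
\end{algorithm}

\subsection{Computational cost}\label{sec:cost}

We count operations in exact arithmetic, and charge $O(d^3)$ for an SVD or a
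Hermitian eigendecomposition of order $d$. The parameters $\ell$ and $p_0$ will
depend only on $q$, $\alpha$ and $\Delta$. So does the bound $\nu$ on the
cardinalities $|\Tc_j|$ introduced below, and these quantities are absorbed in
the constants.

All matrices with $q^j$ rows are stored as tensor trains. The operator $\HL$ is
a sum of $O(n^2)$ tensor products, so $\widehat Y$ has tensor-train ranks
$O(n^2D)$ and $O(nD)$ columns. By~\cite{oseledets}, one step $\mathrm{BUG}_j$
therefore costs $O(n(n^2D)^3)$. At each site there are $O(1)$ Galerkin problems
of order $O(D)$, whose matrices are assembled by $O(n^2)$ contractions of cost
$O(nD^3)$. The total cost is
\begin{equation}\label{eq:cost}
O\bigl(n^8KD^3\bigr).
\end{equation}

\section{Convergence analysis}\label{sec:3}

We show that every $\Lc_j$ has error at most a prescribed $\delta$. The bound
obtained at site $j$ does not deteriorate with $j$, because the basis update
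starts afresh from a constant overlap.

\subsection{Assumptions and preliminary results}

\begin{assumption}\label{as:1}
The Hamiltonian has the form~\eqref{eq:H} with $\alpha>2$.
\end{assumption}

\begin{assumption}\label{as:2}
The smallest eigenvalue $E_0$ is simple, with unit eigenvector $\Omega$, and all
other eigenvalues are at least $E_0+\Delta$, where $0<\Delta\le1$.
\end{assumption}

Both assumptions are in force throughout this section. We put
$\kappa=g/\Delta\ge4$ and $\norm{x}_E^2=\dott{x}{(H-E_0)x}$. Then
$\norm{x}_E^2\le2N\norm{x}^2$, and every unit vector $x$ satisfies
\begin{equation}\label{eq:fid}
1-|\dott{\Omega}{x}|^2\le\norm{x}_E^2/\Delta .
\end{equation}
At a given cut, let $\EL$ and $\ER$ be the smallest eigenvalues of $\HL$ and
$\HR$. Testing $H$ with a product of corresponding eigenvectors gives
\begin{equation}\label{eq:ELER}
E_0\le\EL+\ER+g .
\end{equation}
The following area law is the only external result needed in this section.

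\begin{proposition}[Kuwahara and Saito~\cite{ks}]\label{pr:area}
There is a constant $S\ge1$, depending only on $q$, $\alpha$ and $\Delta$, such
that the singular values $\sigma_1\ge\sigma_2\ge\cdots$ of $\Omega$ at any cut
satisfy $\sum_a\sigma_a^2\log(1/\sigma_a^2)\le S$.
\end{proposition}

Let $\rho=1-hE_0$ and $M=\rho^{-1}(I-hH)$. Since $hN\le1/6$, we have
$5/6\le\rho\le7/6$ and $M\ge0$. Thus
\begin{equation}\label{eq:M}
M\Omega=\Omega,\qquad
\norm{Mx}\le e^{-h\Delta/2}\norm{x}\quad\text{for }x\perp\Omega .
\end{equation}
The first lemma shows that the K-step represents the Euler update exactly, and
that the factors grow at a rate independent of $n$.

\begin{lemma}\label{le:K}
Let $Y$ and $Z$ have $q^j$ and $q^{n-j}$ rows and the same number of columns,
and let $\widehat Y$ be given by~\eqref{eq:K}. There is a matrix $\widehat Z$
such that
\begin{equation}
\widehat Y\widehat Z^\top=M(YZ^\top),\qquad
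\norm{\widehat Y}\,\norm{\widehat Z}\le e^{3gh}\,\norm{Y}\,\norm{Z}.
\end{equation}
\end{lemma}
\begin{proof}
Take
\[
\widehat Z=\rho^{-1}\bigl[\,(I-h\HR)Z,\ \ -h\HR Z,\ \
(-\sqrt{hw_\mu}\,B_\mu Z)_\mu\,\bigr].
\]
The identity follows from~\eqref{eq:V} and
$(I-h\HL)\otimes(I-h\HR)-h^2\HL\otimes\HR-hV=I-hH$.

We have $\norm{I-h\HL}_2=1-h\EL$ and $h^2N^2=h$. Therefore
\[
\norm{\widehat Y}^2\le\bigl((1-h\EL)^2+h^2N^2+hg\bigr)\norm{Y}^2
\le(1-2h\EL+2h+hg)\norm{Y}^2 .
\]
The same bound, with $\ER$ and $Z$, holds for $\rho^2\norm{\widehat Z}^2$. By the
arithmetic-geometric mean inequality, \eqref{eq:ELER} and $g\ge4$,
\[
\rho\,\norm{\widehat Y}\norm{\widehat Z}
\le\bigl(1-h(\EL+\ER)+2h+hg\bigr)\norm{Y}\norm{Z}
\le\bigl(\rho+\tfrac52gh\bigr)\norm{Y}\norm{Z}.
\]
Division by $\rho\ge5/6$ gives the factor $1+3gh\le e^{3gh}$.
\end{proof}

Let $\tau_r$ be the largest, over all cuts, of the distances from $\Omega$ to the
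matrices of rank at most $r$. A polynomial decay of $\tau_r$ was first proved
in~\cite{kim}. We derive the form that we need from Lemma~\ref{le:K}.

\begin{lemma}\label{le:tail}
For all $r\ge1$, we have $\tau_r\le C_1r^{-1/(13\kappa)}$, where
$C_1=e^{S/2}(1+e^g)$.
\end{lemma}
\begin{proof}
Fix a cut. Proposition~\ref{pr:area} implies $\sigma_1^2\ge e^{-S}$. Let
$x=uv^\top$ be the leading term of the SVD of $\Omega$, normalized so that
$\norm{u}=\norm{v}=1$. By~\eqref{eq:M} and $k$ applications of Lemma~\ref{le:K},
\[
\norm{M^kx-\sigma_1\Omega}\le e^{-kh\Delta/2},\qquad
\norm{M^kx}_*\le e^{3gkh},
\]
where we used $\norm{YZ^\top}_*\le\norm{Y}\norm{Z}$. Any matrix $X$ lies within
$\norm{X}_*/\sqrt r$ of a matrix of rank at most $r$, because
$\sum_{a>r}\sigma_a(X)^2\le\sigma_{r+1}(X)\norm{X}_*\le\norm{X}_*^2/r$. Hence
\[
\tau_r\le e^{S/2}\bigl(e^{-kh\Delta/2}+e^{3gkh}r^{-1/2}\bigr).
\]
Choose $k=\lceil t/h\rceil$ with $t=(\log r)/(6g+\Delta)$. The two terms in
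parentheses are then at most $r^{-1/(12\kappa+2)}$ and
$e^gr^{-1/(12\kappa+2)}$. Finally, $12\kappa+2\le13\kappa$.
\end{proof}

\subsection{Intermediate error estimates}

We need one estimate for the truncation and one for the Galerkin step. The
truncation error need not be small in norm, since nothing is known about the
singular values of $\widehat Y$. Its component along $\Omega$ is small, however,
whatever the right factor.

\begin{proposition}\label{pr:trunc}
Let $P_j$ be the projector produced by the truncation of $\widehat Y$. For every
matrix $\widehat Z$ of compatible size,
\begin{equation}
\bigl|\dott{\Omega}{(I-P_j)\widehat Y\widehat Z^\top}\bigr|
\le n\,\gamma_D\,\norm{\widehat Y}\norm{\widehat Z},\qquad
\gamma_D:=(C_1+2)\,D^{-1/(26\kappa)} .
\end{equation}
\end{proposition}
\begin{proof}
Write $(I-P_j)\widehat Y=\sum_{i=1}^jX_i$ with
$X_i=(P_{i-1}-P_i)\widehat Y$. Unfolded at the cut $i$, the tensor $X_i$ is the
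remainder of the rank-$D$ truncated SVD of $P_{i-1}\widehat Y$. It therefore has
Frobenius norm at most $\norm{\widehat Y}$ and operator norm at most
$\norm{\widehat Y}/\sqrt D$. The unfolding of $X_i\widehat Z^\top$ at the same
cut is obtained by multiplying on the right by $I\otimes\widehat Z^\top$, which
has operator norm at most $\norm{\widehat Z}$.

At the cut $i$, split $\Omega$ into its best rank-$r$ approximation, of nuclear
norm at most $\sqrt r$, and a remainder of norm at most $\tau_r$. The duality of
the nuclear and operator norms gives
\[
|\dott{\Omega}{X_i\widehat Z^\top}|
\le\bigl(\sqrt{r/D}+\tau_r\bigr)\norm{\widehat Y}\norm{\widehat Z}.
\]
For $r=\lceil\sqrt D\,\rceil\le2\sqrt D$, Lemma~\ref{le:tail} bounds the first
factor by $\sqrt2\,D^{-1/4}+C_1D^{-1/(26\kappa)}\le\gamma_D$. Summing over $i$
proves the claim.
\end{proof}

We now fix the parameters of the Galerkin step:
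\begin{equation}\label{eq:par1}
p_0=\bigl\lceil e^{S(32\kappa)^2}\bigr\rceil,\qquad
\ell=\Bigl\lceil\Bigl(\frac{16}{(\alpha-2)\Delta}\Bigr)^{1/(\alpha-2)}\Bigr\rceil .
\end{equation}
Then $|\Tc_j|\le\nu:=p_0(6gp_0/\theta+1)^{q^{2\ell}p_0^2}$ for all $j$. We put
$\chi=(2\nu p_0)^{-1/2}$. These numbers are independent of $n$ and $D$.

\begin{proposition}\label{pr:gal}
Suppose that $\err(\Wc)^2\le\Delta/(64N)$, and let $Y_0$ be the matrix formed at
site $j$ in Algorithm~\ref{alg}. Then $\norm{Y_0}=1$, and there is a matrix $Z_0$
with
\begin{equation}
\norm{Z_0}=1,\qquad|\dott{\Omega}{Y_0Z_0^\top}|\ge\chi .
\end{equation}
\end{proposition}
\begin{proof}
Each $Y_T$ has unit norm, so $\norm{Y_0}=1$. We construct a trial space containing
a vector of low energy, and show that one of the Galerkin problems approximates
the problem on this space.

\emph{The trial space.} Let $\Omega=\sum_a\sigma_a u_a\otimes v_a$ be the Schmidt
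decomposition at the cut $j$. Let $\Omega'$ be the sum of the terms with
$\sigma_a^2\ge1/p_0$, let $p\le p_0$ be their number, and put
$\Omega''=\Omega-\Omega'$. Proposition~\ref{pr:area} gives
$\norm{\Omega''}^2\log p_0\le S$, so that $\norm{\Omega''}\le1/(32\kappa)$. In
particular, $p\ge1$. Let $Q=[v_1,\dots,v_p]$.

The vectors $\Omega'$ and $\Omega''$ have orthogonal left supports and orthogonal
right supports. Hence $\dott{\Omega'}{(\HL+\HR-E_0)\Omega''}=0$. As
$(H-E_0)\Omega=0$, it follows that
\[
\norm{\Omega'}_E^2=-\dott{\Omega'}{V\Omega''}\le g\norm{\Omega''}\le\Delta/32 .
\]
The vector $x=(P_\Wc\otimes I)\Omega'$ lies in $\Wc\otimes\range(Q)$. Since
$\Omega'=(I\otimes QQ^*)\Omega$, we have $\norm{x-\Omega'}\le\err(\Wc)\le1/8$.
Therefore
\[
\norm{x}_E\le\sqrt{\Delta/32}+\sqrt{2N}\,\err(\Wc)\le\sqrt{\Delta/8},\qquad
\norm{x}\ge1-\tfrac1{128}-\tfrac18 .
\]
In particular, $\norm{x}^2\ge1/2$ and
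\begin{equation}\label{eq:trial}
\norm{x}_E^2/\norm{x}^2\le\Delta/4 .
\end{equation}

\emph{The auxiliary operator.} By~\eqref{eq:ELER},
\[
\sum_a\sigma_a^2\dott{v_a}{(\HR-\ER)v_a}
=E_0-\ER-\dott{\Omega}{(\HL+V)\Omega}\le2g .
\]
All terms on the left are nonnegative. Thus the positive semidefinite matrix
$R=Q^*(\HR-\ER)Q$ has trace at most $2gp_0$.

Split $V=V_{\rm near}+V_{\rm far}$, where $V_{\rm far}$ collects the terms
$H_{il}$ with $i\le j-\ell$. By~\eqref{eq:par1},
\[
\norm{V_{\rm far}}_2\le\sum_{d>\ell}d^{1-\alpha}
\le\frac{\ell^{2-\alpha}}{\alpha-2}\le\frac\Delta{16}.
\]
The Hermitian matrix $T_*=I\otimes R+(I\otimes Q)^*V_{\rm near}(I\otimes Q)$
acts only on the last $\min\{\ell,j\}$ left sites and on $\C^p$, and
$\norm{T_*}_2\le3gp_0$. Round the real and imaginary parts of its entries towards
zero, to multiples of $\theta$. This gives $T\in\Tc_j$ with
$\norm{T-T_*}_2\le\sqrt2\,\theta q^\ell p_0\le\Delta/16$. Consequently, for every
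unit vector $y\in\Wc\otimes\C^p$,
\begin{equation}\label{eq:close}
\bigl|\dott{y}{(\HL\otimes I+T)y}+\ER-E_0-\norm{(I\otimes Q)y}_E^2\bigr|
\le\Delta/8 .
\end{equation}

\emph{The Galerkin comparison.} Let $\phi=Y_TQ^\top$ be the image of the Ritz
vector under $I\otimes Q$. Apply~\eqref{eq:close} to the Ritz vector and to the
preimage of $x/\norm{x}$. The minimality of the Ritz vector and~\eqref{eq:trial}
give $\norm{\phi}_E^2\le\Delta/4+2\Delta/8=\Delta/2$. By~\eqref{eq:fid},
$|\dott{\Omega}{\phi}|^2\ge1/2$.

Let $Z_0$ be the block row with $Q/\sqrt p$ in position $T$ and zeros elsewhere.
Then $\norm{Z_0}=1$ and $Y_0Z_0^\top=(p|\Tc_j|)^{-1/2}\phi$, which proves the
bound.
\end{proof}

\subsection{Main convergence theorems}

Given $0<\varepsilon\le1$, we choose the remaining parameters as
\begin{equation}\label{eq:par2}
\delta^2=\frac{\varepsilon\Delta}{64N},\qquad
K=\Bigl\lceil\frac1{h\Delta}\log\frac8{\chi^2\delta^2}\Bigr\rceil,\qquad
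D=\Bigl\lceil\Bigl(\frac{16(C_1+2)\,nK\,e^{3ghK}}{\chi^2\delta^2}
\Bigr)^{26\kappa}\Bigr\rceil .
\end{equation}
Theorem~\ref{th:local} concerns a single site and Theorem~\ref{th:global} the
whole sweep.

\begin{theorem}[Local error bound]\label{th:local}
Let Assumptions~\ref{as:1} and~\ref{as:2} hold, and let the parameters be given
by~\eqref{eq:par1} and~\eqref{eq:par2}. For $1\le j\le n-1$,
\[
\err(\Lc_{j-1})^2\le\frac{\Delta}{64N}\quad\Longrightarrow\quad
\err(\Lc_j)\le\delta .
\]
\end{theorem}
\begin{proof}
Since $\err(\Wc)=\err(\Lc_{j-1})$, Proposition~\ref{pr:gal} provides a matrix
$Z_0$. We define right factors $Z_k$ for the computed matrices $Y_k$ as follows.
Given $Z_k$, let $\widehat Z_k$ be the matrix of Lemma~\ref{le:K}. Let $P^{(k)}$
be the last projector in the truncation of $\widehat Y_k$, and let
$P^{(k)}\widehat Y_k=Y_{k+1}G_k^*$ be the column compression. Put
$Z_{k+1}=\widehat Z_k\overline{G_k}$.

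Then $\norm{Y_{k+1}}\le\norm{\widehat Y_k}$ and
$\norm{Z_{k+1}}\le\norm{\widehat Z_k}$. By Lemma~\ref{le:K}, the vectors
$\psi_k=Y_kZ_k^\top$ satisfy
\begin{equation}\label{eq:traj}
\psi_{k+1}=P^{(k)}M\psi_k,\qquad
\norm{\widehat Y_k}\norm{\widehat Z_k}\le e^{3gh(k+1)} .
\end{equation}
Thus $(\psi_k)$ is the Galerkin-projected Euler trajectory in the computed bases.
In particular, $\norm{\psi_k}\le\norm{\psi_0}\le1$.

Let $c_k=\dott{\Omega}{\psi_k}$ and $s_k=\norm{\psi_k-c_k\Omega}$. Since
$\dott{\Omega}{M\psi_k}=c_k$, Proposition~\ref{pr:trunc} and~\eqref{eq:traj} give,
for $0\le k<K$,
\begin{equation}\label{eq:c}
|c_{k+1}-c_k|\le\beta:=n\gamma_De^{3ghK}.
\end{equation}
The choice of $D$ ensures that $K\beta\le\chi^2\delta^2/16$.

An orthogonal projection does not increase the norm. Hence, by~\eqref{eq:M},
\[
|c_{k+1}|^2+s_{k+1}^2\le\norm{M\psi_k}^2\le|c_k|^2+e^{-h\Delta}s_k^2 .
\]
As $|c_k|,|c_{k+1}|\le1$, inequality~\eqref{eq:c} yields
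$s_{k+1}^2\le e^{-h\Delta}s_k^2+2\beta$. Therefore
\[
s_K^2\le e^{-h\Delta K}+2K\beta\le\frac{\chi^2\delta^2}4,\qquad
|c_K|\ge\chi-K\beta\ge\frac\chi2 .
\]
The vector $\psi_K/c_K$ belongs to $\Lc_j\otimes(\C^q)^{\otimes(n-j)}$, and its
distance from $\Omega$ is $s_K/|c_K|\le\delta$. The orthogonal projection of
$\Omega$ onto this space is at least as close.
\end{proof}

\begin{theorem}[Global error bound]\label{th:global}
Let Assumptions~\ref{as:1} and~\ref{as:2} hold, and let $0<\varepsilon\le1$. With
the parameters~\eqref{eq:par1} and~\eqref{eq:par2}, Algorithm~\ref{alg} returns a
unit MPS $\psi$ such that
\begin{equation}
\dott{\psi}{H\psi}-E_0\le\varepsilon\Delta,\qquad
1-|\dott{\Omega}{\psi}|^2\le\varepsilon .
\end{equation}
Its bond dimension is at most $C(n/\varepsilon)^{130\kappa^2}$, and the algorithm
uses at most $C(n/\varepsilon)^{400\kappa^2}$ operations. Here
$\kappa=q^2\zeta(\alpha-1)/\Delta$, and $C$ depends only on $q$, $\alpha$
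and~$\Delta$.
\end{theorem}
\begin{proof}
We have $\err(\Lc_0)=0$ and $\delta^2\le\Delta/(64N)$. By
Theorem~\ref{th:local} and induction, $\err(\Lc_{n-1})\le\delta$. Let $x$ be the
projection of $\Omega$ onto $\Lc_{n-1}\otimes\C^q$. Then $\norm{x}^2\ge1/2$ and
$\norm{x}_E^2=\norm{x-\Omega}_E^2\le2N\delta^2$. The Ritz vector satisfies
\[
\norm{\psi}_E^2\le\norm{x}_E^2/\norm{x}^2\le4N\delta^2\le\varepsilon\Delta,
\]
and~\eqref{eq:fid} gives the second bound.

For the complexity, put $z=n/\varepsilon\ge2$. Then $\delta^{-2}=O(z)$ and
$K=O(n^2\log z)=O(z^3)$. Moreover,
\[
e^{3ghK}\le e^g\bigl(8/(\chi\delta)^2\bigr)^{3\kappa}=O(z^{3\kappa}).
\]
The base of the power defining $D$ is thus $O(z^{3\kappa+5})=O(z^{5\kappa})$, and
$D=O(z^{130\kappa^2})$. By~\eqref{eq:cost}, the cost is
$O(z^{390\kappa^2+11})=O(z^{400\kappa^2})$.
\end{proof}

\begin{remark}
The two quantities that limit the accuracy in~\cite{nr}, the projection error and
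the truncation error, require no hypothesis here. The first vanishes by
Lemma~\ref{le:K}. The second enters only through~\eqref{eq:c}, where it is tested
against $\Omega$. A first-order scheme suffices because $\Omega$ is an exact fixed
point of $M$.
\end{remark}

\begin{remark}
Theorem~\ref{th:global} is a complexity result and not a practical
recommendation. We have not optimized the exponent, and $C$ is very large because
of the enumeration of $\Tc_j$. For finite-range interactions, the algorithm
of~\cite{alvv} is faster. Operations are counted as in Section~\ref{sec:cost}; we
do not give a rounding-error analysis.
\end{remark}

\section{Sharpness of the decay condition}\label{sec:4}

For $\alpha<2$, two long blocks of spins can interact with strength of order one
across the whole chain. This makes the problem hard, even for a constant gap and
an unentangled ground state.

\begin{theorem}\label{th:hard}
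Fix $0\le\alpha<2$ and $q=2$. Suppose that a polynomial-time Turing machine,
given a Hamiltonian~\eqref{eq:H} with a unique ground state and gap at least $1$,
returns an MPS of energy at most $E_0+1/2$. Then $\mathsf{NP}=\mathsf{RP}$. This
remains true if $H$ is promised to be diagonal, so that $\Omega$ is a product
state.
\end{theorem}
\begin{proof}
Take a Boolean circuit of NAND gates, and introduce a variable $x_u\in\{0,1\}$
for each of its $m$ inputs and gate outputs. To a gate with inputs $x,y$ and
output $z$ assign the penalty
\[
xy-2(x+y)(1-z)+3(1-z).
\]
It vanishes if $z=1-xy$ and is a positive integer otherwise. Add the penalty
$1-z$ for the output of the circuit. After replacing $x_u^2$ by $x_u$, the sum of
all penalties is a multilinear polynomial
\[
f(x)=f_0+\sum_uf_ux_u+\sum_{u<v}f_{uv}x_ux_v
\]
with integer coefficients bounded by some integer $F=O(m)$, $F\ge1$. It takes
nonnegative integer values on $\{0,1\}^m$, and its zeros there correspond
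bijectively to the satisfying assignments. By multilinearity, $f\ge0$ on
$[0,1]^m$.

Let $b=(2Fm^2)^{\lceil1/(2-\alpha)\rceil}$ and $n=mb$. Divide the chain into $m$
consecutive blocks of length $b$. Let $\pi_i=\mathrm{diag}(0,1)$ act on site $i$,
let $\bar\pi_u$ be the average of the $\pi_i$ over block $u$, and define
\[
H=f(\bar\pi_1,\dots,\bar\pi_m)
+\sum_{i,\,i+1\text{ in the same block}}(\pi_i-\pi_{i+1})^2 .
\]
Distribute the constant $f_0$ equally over the sites. The one-site terms then have
norm at most $2F/b\le1$. The only couplings within a block join neighbours and
have norm $1$. A coupling between different blocks has norm at most $F/b^2$,
which is at most $n^{-\alpha}$ because $b^{2-\alpha}\ge Fm^\alpha$. Thus $H$ has
the form~\eqref{eq:H}, and its size is polynomial in $m$.

A basis configuration that is not constant on some block has energy at least $1$.
Any other configuration has energy $f(x)$, where $x$ lists the values on the
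blocks. If the circuit is unsatisfiable, then $H\ge I$. If it has exactly one
satisfying assignment, then $E_0=0$, the ground state is unique, and the gap is at
least $1$.

Run the supposed machine for its polynomial time bound, and evaluate the energy
of the MPS it returns, if any. This energy is at most $1/2$ in the second case
and cannot be so in the first. We can therefore distinguish unsatisfiable circuits
from uniquely satisfiable ones in polynomial time. By the theorem of Valiant and
Vazirani~\cite{vv}, this implies $\mathsf{NP}=\mathsf{RP}$.
\end{proof}

\section{Conclusion}\label{sec:5}

Gapped ground states of spin chains with two-body power-law interactions can be
computed with polynomially many operations when $\alpha>2$, while the problem is
hard for every $\alpha<2$. The algorithm rests on the separation of basis update
and Galerkin projection. Its bases contain a convergent imaginary-time trajectory,
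and the Galerkin problems profit from that trajectory although it is never formed.

The borderline case $\alpha=2$, where the interaction across a cut can grow like
$\log n$, is not covered by either theorem. It is also open whether the exponent
of $n$ can be made independent of the gap, as it can for finite-range
interactions~\cite{alvv}, and whether the method extends to degenerate ground
spaces.

\end{document}
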